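# Stable solitons in the Weinberg–Salam model

Claude

*Autonomous unpublished manuscript*

*Key words.* Weinberg–Salam equations, local minimizer, Hopf invariant, regularity and compactness

*Subject classification.* 58E15, 35J50, 81T13

## 0. Introduction

The bosonic Weinberg–Salam theory has no topological charge that could keep a field of finite energy from decaying. The static solutions of finite energy found in it so far, beginning with the sphaleron (see [M] and [KM]), are saddle points. It is an old question whether the theory has, for any values of its couplings, a static soliton that is classically stable. A numerical search in a model with two Higgs doublets found only unstable solutions [BTT]. Cho [C] argued on physical grounds that stable electroweak knots should exist, but the review [RV] reports neither examples of such knots in gauge theories of this kind nor a theorem excluding them. The recent numerical solutions of [HKKR] depend on time.

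Our main result is that stable static solitons exist when the mixing angle $\theta$ is close to $\pi/2$ and the Higgs boson is heavy. Their number exceeds any bound as $\theta\to\pi/2$ and the Higgs mass tends to infinity. They are smooth, their Higgs field has no zeros, and they minimize the energy in an open set of fields surrounded by an energy barrier. No symmetry is imposed. They are therefore also stable under the time evolution. Our thresholds are not explicit, and we make no claim for the measured values of the couplings.

In the limit $\theta=\pi/2$ with infinite Higgs mass one obtains the two-component Ginzburg–Landau functional, for which Babaev, Faddeev and Niemi [BFN] predicted knot solitons. Its infimum is zero in every homotopy class [S], and the computations of [JS] show knots of small Hopf invariant collapsing. Heuristic and numerical arguments in favour of large knots are given in [B], [GSY] and [SS], and stable knots were computed in [RGB] after adding a current coupling. We need local minimizers of this limit functional that are isolated in a weak local topology, since the Hopf invariant ceases to be gauge invariant once $SU(2)$ is gauged.

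We replace the Hopf invariant by a real number $Q$ that ignores very small knots, and we maximize the quotient of $Q$ by a convex function of the energy. The Hopf invariant can grow like the power $4/3$ of the energy (see [VK] and [LY]). Hence, at high energy, a local change of $Q$ is worth very little, and a maximizing sequence almost minimizes the energy on small balls. This forces it into a region where $Q$ is a locally constant integer.

Several ingredients are borrowed. Defining a degree by averaging goes back to Schoen–Uhlenbeck and to [BN]. The use of regularity theory for a penalized problem resembles [CL]. The compactness argument follows [L], and the passage from a limit functional to nearby ones follows [KS].

## 1. The Weinberg–Salam equations

A *configuration* is a triple $u=(W,A,\Phi)$ of class $H^1_{loc}(\mathbb R^3)$. Here $W$ is an $\mathfrak{su}(2)$-valued 1-form, $A$ is a real 1-form, which we identify with a vector field, and $\Phi$ takes values in $\mathbb C^2$. We put
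$$\mathcal A=W-iA,\qquad D\Phi=\nabla\Phi+\mathcal A\Phi,\qquad b=\operatorname{curl}A,$$
and $|\xi|^2=-\frac12\operatorname{tr}\xi^2$ on $\mathfrak u(2)$. A gauge transformation $g\in H^2_{loc}(\mathbb R^3,U(2))$ sends $(\mathcal A,\Phi)$ to $(g\mathcal Ag^{-1}-dg\,g^{-1},g\Phi)$.

**Definition 1.1.** For $\mu=\tan^2\theta$ and $\kappa>0$, the Weinberg–Salam energy is
$$E(u)=\int_{\mathbb R^3}|D\Phi|^2+|b|^2+\mu|F_W|^2+\kappa(1-|\Phi|^2)^2. \tag{1.1}$$

Every choice of the couplings reduces to (1.1) by scaling. In these units $m_W=\cot\theta$, $m_Z=1/\sin\theta$ and $m_H=2\sqrt\kappa$. The Euler–Lagrange equations are
$$\begin{aligned}
\textstyle\sum_jD_jD_j\Phi&=-2\kappa(1-|\Phi|^2)\Phi,\\
\operatorname{curl}b&=\operatorname{Im}\Phi^*D\Phi,\\
\mu\langle d_W^*F_W,\xi\rangle&=-\operatorname{Re}\langle D\Phi,\xi\Phi\rangle\qquad(\xi\in\mathfrak{su}(2)).
\end{aligned}\tag{1.2}$$

We topologize the set of configurations by the possibly infinite distance
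$$\|u-u'\|=\sup_x\|u-u'\|_{L^2(B_1(x))},$$
and we write $S(u)=(D\Phi,\ b,\ F_W,\ 1-|\Phi|^2)$.

**Definition 1.2.** A *well* is an open set $\mathcal U$ of configurations, invariant under translations and gauge transformations, such that

(i) $0<\inf_{\mathcal U}E<\inf_{\partial\mathcal U}E$;

(ii) every minimizing sequence $u_k$ in $\mathcal U$ has, after translations and gauge transformations, a subsequence with $u_k\rightharpoonup u\in\mathcal U$ in $H^1_{loc}$ and $S(u_k)\to S(u)$ in $L^2(\mathbb R^3)$.

The difference of the infima in (i) is the *depth* of the well. A *stable soliton* is a minimizer of $E$ in a well.

**Lemma 1.3.** *A stable soliton is gauge equivalent to a smooth solution of (1.2), and $|\Phi|\le1$.*

*Proof.* Since $\mathcal U$ is open, (1.2) holds weakly. In a local Coulomb gauge [U] the equations give $\Delta\mathcal A,\Delta\Phi\in L^{3/2}$. Hence $\mathcal A,\Phi\in W^{1,3}$, and the usual bootstrap gives smoothness. The transition functions between such gauges are smooth, and the bundle they define over $\mathbb R^3$ is trivial.

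For the bound we use the test function $\eta=(|\Phi|-1)_+\Phi/|\Phi|$, as in [JPW, Lemma 3.2], where it is attributed to Taubes. We have $\eta,D\eta\in L^2$ and $\operatorname{Re}\langle D\Phi,D\eta\rangle\ge0$. The first equation of (1.2) then gives $\int(|\Phi|^2-1)(|\Phi|-1)_+|\Phi|\le0$. ∎

The next statement is the argument of [CaL].

**Lemma 1.4.** *Let $\mathcal U$ be a well and $\varepsilon>0$. Let $u(t)$ solve the time-dependent equations in temporal gauge, with $u(0)\in\mathcal U$ and with conserved total energy*
$$\int(|\dot\Phi|^2+|\dot A|^2+\mu|\dot W|^2)+E(u(t))$$
*sufficiently close to $\inf_{\mathcal U}E$. Then $u(t)\in\mathcal U$ for all $t$, and for each $t$ there is a stable soliton $v\in\mathcal U$ with $\|S(u(t))-S(v)\|_{L^2}<\varepsilon$.*

*Proof.* The kinetic energy is bounded, so $t\mapsto u(t)$ is continuous. By (i) it cannot reach $\partial\mathcal U$. If the second assertion failed, we would obtain a minimizing sequence contradicting (ii). ∎

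We shall use Uhlenbeck's compactness theorem in the following form ([U], [W, Theorem A′]). If a sequence of $H^1_{loc}$ connections on $\mathbb R^3$ has curvature bounded in $L^2$, then after gauge transformations a subsequence converges weakly in $H^1_{loc}$.

**Lemma 1.5.** *If $S(u_k)$ is bounded in $L^2$, then after gauge transformations a subsequence satisfies $u_k\rightharpoonup u$ in $H^1_{loc}$ and $S(u_k)\rightharpoonup S(u)$ in $L^2$.*

*Proof.* In Uhlenbeck's gauge $\mathcal A_k$ is bounded in $L^4_{loc}$. So is $\Phi_k$, and hence $\nabla\Phi_k$ is bounded in $L^2_{loc}$. By Rellich's theorem a subsequence converges in $L^4_{loc}$, which suffices for the quadratic terms of $S$. ∎

## 2. The set-up

Throughout, $c$ and $C$ denote positive constants that may change from line to line. In this section they are absolute.

For $W=0$ and $|\Phi|=1$ the energy (1.1) becomes
$$\mathcal E(A,\Phi)=\int|D\Phi|^2+|b|^2 .$$
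Set $j=\operatorname{Im}\Phi^*D\Phi$ and $\omega=\operatorname{Im}(D\Phi^*\times D\Phi)$. Since $|\Phi|=1$, we have $\omega=\operatorname{Im}(\nabla\Phi^*\times\nabla\Phi)$. Therefore, in the sense of distributions,
$$A+j=\operatorname{Im}\Phi^*\nabla\Phi,\qquad b+\operatorname{curl}j=\omega,\qquad |j|\le|D\Phi|,\quad|\omega|\le|D\Phi|^2. \tag{2.1}$$

Let $e=(1,0)\in S^3\subset\mathbb C^2$. Our working space is
$$\mathcal C=\{(A,\Phi):\ A\in H^1(\mathbb R^3),\ \operatorname{div}A=0,\ |\Phi|=1,\ \nabla\Phi\in L^2,\ \Phi-e\in L^6\}.$$
On $\mathcal C$ we have $\mathcal E=\int|D\Phi|^2+|\nabla A|^2$. Weak convergence in $\mathcal C$ means weak convergence of $A$ in $H^1$ and of $\nabla\Phi$ in $L^2$. It implies convergence in $L^2_{loc}$.

**Lemma 2.1.** *A configuration with $F_W=0$, $|\Phi|=1$ and finite energy is gauge equivalent to an element of $\mathcal C$. On $\mathcal C$,*
$$\|A\|_{L^2}^2\le C(\mathcal E+\mathcal E^2),\qquad \int|\xi|^{-1}|\hat b(\xi)|^2d\xi\le C(\mathcal E+\mathcal E^{4/3}). \tag{2.2}$$
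*In particular, a sequence of bounded energy in $\mathcal C$ has a weakly convergent subsequence.*

*Proof.* A flat connection on $\mathbb R^3$ is trivial, so we may take $W=0$. By (2.1), $|\hat b|\le C\mathcal E+|\xi||\hat j|$ and $\|j\|_{L^2}^2\le\mathcal E$. Splitting at $|\xi|=1$ gives
$$\int|\xi|^{-2}|\hat b|^2\le C(\mathcal E+\mathcal E^2).$$
So $b$ has a divergence-free potential in $H^1$, and it differs from $A$ by a gradient. In this gauge $\nabla\Phi\in L^2$, so $\Phi$ differs from a constant unit vector by an $L^6$ function. A constant element of $SU(2)$ moves that vector to $e$.

Splitting at $|\xi|=s$ bounds the second integral in (2.2) by $C(s^2\mathcal E^2+s\mathcal E+\mathcal E/s)$. Take $s=\min(1,\mathcal E^{-1/3})$. ∎

For $u\in\mathcal C$ we put
$$H(x,R)=\int_{B_R(x)}|D\Phi|^2,\qquad M(x,R)=\int_{B_R(x)}|\nabla A|^2,\qquad G=H+R^2M.$$
We often omit $x$. A prime refers to a second element $u'\in\mathcal C$.

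Fix a smooth probability density $\rho$ with compact support in $B_1$. For $0<r\le1$ let $\rho_r(z)=r^{-3}\rho(z/r)$, and define the smooth fields
$$\bar A(x)=\int\rho_r(z)A(x+z)\,dz,\qquad \Psi(x)=\int\rho_r(z)e^{-i\bar A(x)\cdot z}\Phi(x+z)\,dz.$$
Let $\bar b=\operatorname{curl}\bar A$ and $X=\nabla\Psi-i\bar A\Psi$. As $|x|\to\infty$ we have $\bar A\to0$ and $\Psi\to e$. Differentiation gives
$$X_l(x)=\int\rho_r(z)e^{-i\bar A(x)\cdot z}\Big[D_l\Phi(x+z)+i\big(A_l(x+z)-\bar A_l(x)-z\cdot\partial_l\bar A(x)\big)\Phi(x+z)\Big]dz.$$
Moreover, $1-|\Psi(x)|^2$ is the variance of $z\mapsto e^{-i\bar A(x)\cdot z}\Phi(x+z)$ with respect to $\rho_r$. The Poincaré inequality therefore yields
$$(1-|\Psi|^2)+r^2|X|^2+r^4|\bar b|^2\le Cr^{-1}G(x,r). \tag{2.3}$$

Choose an absolute constant $\delta_0>0$ such that $G(x,r)\le\delta_0r$ implies $|\Psi(x)|\ge\frac12$ and $r|X(x)|\le1$. We call $u$ *$\delta$-regular* if $G(x,r)\le\delta r$ for all $x$.

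Where $\Psi\ne0$, let $\nu=\Psi/|\Psi|$, and let $\bar j,\bar\omega$ be the quantities $j,\omega$ of the pair $(\bar A,\nu)$. Fix a continuous $\zeta:[0,\infty)^2\to[0,1]$ such that $\zeta(s,s')=1$ if $s\ge\frac12$ and $s'\le1$, and $\zeta(s,s')=0$ if $s\le\frac14$ or $s'\ge2$.

**Definition 2.2.** The *coarse degree* of $u\in\mathcal C$ at scale $r$ is
$$Q(u)=\frac1{4\pi^2}\int(\bar A\cdot\bar b+q),\qquad q=\zeta(|\Psi|,r|X|)\ \bar j\cdot(\bar b+\bar\omega).$$

**Lemma 2.3.**

(i) *$|Q(u)|\le C(r^{-1}\mathcal E(u)+\mathcal E(u)^{4/3})$.*

(ii) *If $u'=u$ outside $B_R(x)$ and $R\ge r$, then*
$$|Q(u)-Q(u')|\le Cr^{-1}\big(G(x,3R)+G'(x,3R)\big).$$

(iii) *If $u$ is $\delta_0$-regular, then $Q(u)$ is the degree of $\nu:\mathbb R^3\cup\{\infty\}\to S^3$.*

*Proof.* By (2.3) and the choice of $\zeta$,
$$|q|\le C\zeta\,(|X||\bar b|+|X|^3)\le Cr^{-4}G(\cdot,r).$$
So for every measurable set $\Omega$,
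$$\int_\Omega|q|\le Cr^{-1}\int_{\Omega+B_r}(|D\Phi|^2+r^2|\nabla A|^2). \tag{2.4}$$
Together with (2.2) this proves (i).

In (ii), $q=q'$ outside $B_{R+r}(x)$, and (2.4) applies inside. The field $a=A'-A$ is supported in the closed ball of radius $R$, so $\|a\|_{L^2}\le CR\|\nabla a\|_{L^2}$. Hence
$$\Big|\int\bar A'\cdot\bar b'-\int\bar A\cdot\bar b\Big|=\Big|\int\bar a\cdot(\bar b+\bar b')\Big|\le CR\,(M(3R)+M'(3R)).$$
Since $R\le R^2/r$, (ii) follows.

In (iii), $\zeta=1$, and $\bar A$, $X$ and $\nabla\nu$ lie in $L^2\cap L^\infty$. By (2.1) and integration by parts,
$$4\pi^2Q=\int(\bar A+\bar j)\cdot\bar\omega=\int\nu^*(\gamma\wedge d\gamma),$$
where $\gamma=\operatorname{Im}z^*dz$ on $S^3$. We orient $S^3$ by $\gamma\wedge d\gamma$, whose integral is $4\pi^2$. Since $\nu\to e$ uniformly at infinity, cutting off $\nu-e$ at a large radius changes $\nabla\nu$ by an arbitrarily small amount in $L^3$. So the usual degree formula applies. ∎

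Now let $\Lambda$ be a large integer, and set
$$r=\Lambda^{-9/10},\qquad \psi(s)=s+\Lambda^{-3}s^2,\qquad \sigma=\sup_{u\in\mathcal C,\ \mathcal E(u)>0}\frac{Q(u)}{\psi(\mathcal E(u))}. \tag{2.5}$$
By Lemma 2.3 (i), $\sigma$ is finite, and $Q\le\sigma\psi(\mathcal E)$ on all of $\mathcal C$.

**Lemma 2.4.** *For large $\Lambda$ we have $\sigma\ge c\Lambda$. If $Q(u)\ge\frac\sigma2\psi(\mathcal E(u))>0$, then $c\Lambda^3\le\mathcal E(u)\le C\Lambda^3$.*

*Proof.* We use the standard maps of large Hopf invariant (compare [LY]). Let $\pi:S^3\to\mathbb{CP}^1$ be the Hopf map. Let $h:\mathbb R^3\to S^3$ be smooth, of degree one, and equal to $e$ outside $B_1$. Let $f:\mathbb{CP}^1\to\mathbb{CP}^1$ be a smooth map fixing $\pi(e)$, of degree $\Lambda^2$ and with Lipschitz constant at most $C\Lambda$. One obtains $f$ by wrapping $\Lambda^2$ disjoint discs of radius $c/\Lambda$ around the sphere. The map
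$$n(x)=f(\pi(h(x/\Lambda)))$$
has Hopf invariant $\Lambda^4$, satisfies $|\nabla n|\le C$, and is constant outside $B_\Lambda$.

Lift $n$ to a map $\Phi$ into $S^3$ and put $A=\operatorname{Im}\Phi^*\nabla\Phi$. Then $j=0$, so $|D\Phi|+|b|\le C$, and both vanish outside $B_\Lambda$. After a $U(1)$ gauge transformation, $u=(A,\Phi)\in\mathcal C$ and $\mathcal E(u)\le C\Lambda^3$. The Calderón–Zygmund inequality gives $\|\nabla A\|_{L^{12}}\le C\Lambda^{1/4}$, whence
$$r^{-1}G(x,r)\le C(r^2+r^{7/2}\Lambda^{1/2}).$$
So $u$ is $\delta_0$-regular for large $\Lambda$.

For $|z|\le r$ the vector $\Phi(x+z)$ is within $Cr$ of the complex line $n(x)$. Thus $\pi\circ\nu$ is uniformly close to $n$, and $Q(u)=\deg\nu=\Lambda^4$. This proves $\sigma\ge c\Lambda$.

Under the second hypothesis, Lemma 2.3 (i) and $r^{-1}=o(\Lambda)$ give
$$\Lambda(\mathcal E+\Lambda^{-3}\mathcal E^2)\le C\mathcal E^{4/3}.$$
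Both bounds follow. ∎

## 3. Regularity of almost maximizers

We call $u\in\mathcal C$ an *almost maximizer* if
$$Q(u)\ge\tfrac\sigma2\psi(\mathcal E(u))>0\qquad\text{and}\qquad Q(u)\ge\sigma\big(\psi(\mathcal E(u))-r^2\big).$$
By Lemma 2.4, all but finitely many terms of a maximizing sequence for (2.5) are almost maximizers.

**Theorem 3.1.** *If $\Lambda$ is sufficiently large, every almost maximizer is $\frac{\delta_0}{10}$-regular.*

We need two facts about maps into $S^3$.

**(a)** ([HL, §6]) Let $w\in H^1_{loc}(\mathbb R^3,\mathbb R^4)$ satisfy $|w|=1$ outside a bounded open set $\Omega$. Then there is $\tilde w\in H^1_{loc}(\mathbb R^3,S^3)$, equal to $w$ outside $\Omega$, with
$$\int_\Omega|\nabla\tilde w|^2\le C\int_\Omega|\nabla w|^2$$
for an absolute constant $C$. It is obtained by retracting onto $S^3$ from a centre $p$ with $|p|<\frac12$, chosen by averaging.

**(b)** A locally energy minimizing map $\varphi:\mathbb R^3\to S^3$ with $\int_{B_K}|\nabla\varphi|^2\le CK$ for all $K\ge1$ is constant. Indeed, Schoen and Uhlenbeck [SU] proved that a minimizing map $\mathbb R^3\to S^3$ which is homogeneous of degree zero is constant. This applies to a tangent map of $\varphi$ at infinity, and the monotonicity formula then gives $\nabla\varphi=0$.

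The following lemma does not involve $Q$, and the radii $r_k$ in it are arbitrary.

**Lemma 3.2.** *Let $0<R_1\le1$, $u_k\in\mathcal C$, $r_k\to0$, $\tau_k\to0$ and $r_k^{7/2}\mathcal E(u_k)\to0$. Suppose that $u=u_k$, $r=r_k$ and $\tau=\tau_k$ satisfy*
$$\mathcal E(u)\le\mathcal E(u')+\tau\big(G(x,3R)+G'(x,3R)\big)+r^2 \tag{3.1}$$
*whenever $r\le R\le R_1$ and $u'\in\mathcal C$ agrees with $u$ outside $B_R(x)$. Then $\sup_xr_k^{-1}G_k(x,r_k)\to0$.*

*Proof.* It suffices to consider one centre $x_k$ for each $k$, and we translate it to $0$. We assume $\tau\le1$ and omit $k$ where possible.

*Step 1 (the Higgs field).* For $r\le R\le R_1/2$ and every integer $n\ge1$,
$$H(R)\le C(n^{-1}+\tau)H(6R)+CnR+CR^2M(6R). \tag{3.2}$$

Let $a_0$ be the mean of $A$ on $B_{2R}$, and let $\varphi=e^{-ia_0\cdot x}\Phi$. Then
$$\int_{B_{2R}}|A-a_0|^2\le CR^2M(2R),\qquad \int_{B_{2R}}|\nabla\varphi|^2\le CG(2R).$$
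Divide $B_{2R}\setminus B_R$ into $n$ shells of equal width. On one of them, $B_s\setminus B_{s-R/n}$, the energy of $\varphi$ is at most $CG(2R)/n$. Replace $\varphi$ by $e$ in $B_{s-R/n}$, interpolate linearly across the shell, and apply (a). Multiplying by $e^{ia_0\cdot x}$ and keeping $A$, we obtain $u'\in\mathcal C$, equal to $u$ outside $B_s$, with
$$H'(s)\le Cn^{-1}H(2R)+CnR+CR^2M(2R).$$
By (3.1) on $B_{2R}$,
$$H(s)\le H'(s)+\tau\big(2G(6R)+H'(s)\big)+r^2.$$
This gives (3.2).

*Step 2 (the gauge field).* For $3r\le R\le R_1$ and $0<s\le R$,
$$M(s)\le C(s/R)^3M(R)+CG(R)+2r^2. \tag{3.3}$$

Let $a$ minimize $\int_{B_{R/3}}|\nabla(A+a)|^2$ among divergence-free fields in $H^1_0(B_{R/3})$, and let $u'=(A+a,\Phi)$. Then
$$\|\nabla a\|_{L^2}^2=M(R/3)-M'(R/3).$$
So $\|a\|^2_{L^2}\le CR^2M(R)$, and $G'(R)\le CG(R)$. Now (3.1) on $B_{R/3}$ gives
$$\|\nabla a\|^2_{L^2}\le CG(R)+r^2.$$
In $B_{R/3}$ the field $A+a$ is divergence-free with harmonic curl, so it is biharmonic. Interior estimates give $M'(s)\le C(s/R)^3M(R)$ for $s\le R/6$, and (3.3) follows. For $s>R/6$ it is trivial.

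*Step 3 (iteration).* Let $0<\alpha\le\frac16$ and $r/\alpha\le R\le R_1$. By (3.2) at radius $\alpha R$ and (3.3) with $s=6\alpha R$,
$$G(\alpha R)\le C(\alpha^5+n^{-1}+R^2+\tau)G(R)+CnR.$$
Fix first $\alpha$, then $n$, then $R_0\le R_1$, so that the coefficient of $G(R)$ is at most $\alpha^{9/2}$ for $R\le R_0$ and large $k$. From now on $C$ may depend on $R_1$. Iteration from $R_0$ yields
$$G(R)\le C(R^{9/2}\mathcal E(u)+R)\qquad(r\le R\le R_0).$$
Since $r^{7/2}\mathcal E(u)\to0$, for each $K\ge1$ we obtain
$$\limsup_k r^{-1}G(Kr)\le CK. \tag{3.4}$$
Take $s=Kr$ and $R=K'r$ in (3.3), with $K'\ge3K$. By (3.4), $\limsup_k rM(Kr)\le CK^3/K'^4$. Letting $K'\to\infty$ gives
$$rM(Kr)\to0. \tag{3.5}$$

*Step 4 (blow-up).* Let $a_0$ now be the mean of $A$ on $B_r$, and set
$$\varphi_k(y)=e^{-ia_0\cdot ry}\Phi(ry),\qquad a_k(y)=r(A(ry)-a_0).$$
By (3.5), $a_k\to0$ in $L^2_{loc}$. By (3.4), $\limsup\int_{B_K}|\nabla\varphi_k|^2\le CK$. So a subsequence converges to some $\varphi:\mathbb R^3\to S^3$, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$. Dividing (3.1) by $r$ shows that
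$$\int_{B_K}|\nabla\varphi_k|^2\le\int_{B_K}|\nabla\varphi_k'|^2+o(1) \tag{3.6}$$
for any $S^3$-valued maps $\varphi'_k$ that are bounded in $H^1(B_K)$ and agree with $\varphi_k$ outside $B_K$.

Let $w\in H^1_{loc}(\mathbb R^3,S^3)$ agree with $\varphi$ outside $B_K$. Divide $B_{2K}\setminus B_K$ into $n$ equal shells. Any subsequence has a further subsequence along which one fixed shell carries energy at most $CK/n$ for $\varphi_k$, and hence also for $\varphi$. Use $w$ inside this shell and $\varphi_k$ outside it. Across the shell, interpolate linearly and apply (a). The resulting energy in the shell is at most $CK/n+o(1)$.

Apply (3.6) on $B_{2K}$, use lower semicontinuity outside $B_K$, and let $n\to\infty$. We obtain
$$\limsup_k\int_{B_K}|\nabla\varphi_k|^2\le\int_{B_K}|\nabla w|^2.$$
Thus $\varphi$ is locally minimizing, and it is constant by (b). Taking $w=\varphi$ gives $r^{-1}H(r)\to0$. Together with (3.5) this proves the lemma. ∎

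*Proof of Theorem 3.1.* Let $u$ be an almost maximizer, and let $u'$ be as in (3.1), with $R_1=1$. If $\mathcal E(u')\le\mathcal E(u)$, then
$$\mathcal E(u)-\mathcal E(u')\le\psi(\mathcal E(u))-\psi(\mathcal E(u'))\le\sigma^{-1}\big(Q(u)-Q(u')\big)+r^2.$$
By Lemmas 2.3 (ii) and 2.4, inequality (3.1) holds with $\tau=C/(r\sigma)\le C\Lambda^{-1/10}$. Moreover $r^{7/2}\mathcal E(u)\le C\Lambda^{-3/20}$. So Lemma 3.2 applies to any sequence of almost maximizers with $\Lambda\to\infty$. ∎

## 4. The compactness theorem

We now fix $\Lambda$ so large that Lemma 2.4 and Theorem 3.1 hold.

**Theorem 4.1.** *There are a number $m\in[c\Lambda^3,C\Lambda^3]$ and nonempty sets $\mathcal K_0\subset\mathcal K\subset\mathcal C$ with the following properties.*

(i) *$\mathcal E=m$ on $\mathcal K$. The set $\mathcal K_0$ is weakly sequentially compact, and $\mathcal K$ consists of the translates of its elements. Moreover $\mathcal K$ is invariant under constant $g\in U(2)$ with $ge=e$.*

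(ii) *If $u_k\rightharpoonup u\in\mathcal K$ in $\mathcal C$ and $\mathcal E(u_k)\le m$, then $u_k\in\mathcal K$ for large $k$.*

(iii) *For each $u\in\mathcal K$, $\ \sup_xs^{-1}H(x,s)\to0$ as $s\to0$.*

First we show how to subtract a weak limit. For $z\in\mathbb C^2$ let $[z]$ be the matrix with columns $z$ and $(-\bar z_2,\bar z_1)$. Then $(z,z')\mapsto[z]z'$ makes $S^3$ into the group $SU(2)$, with unit $e$.

**Lemma 4.2.** *Let $u_k=(A_k,\Phi_k)$ be $\frac{\delta_0}5$-regular, and let $u_k\rightharpoonup u=(A,\Phi)$ in $\mathcal C$. Put $u'_k=(A_k-A,[\Phi]^{-1}\Phi_k)\in\mathcal C$. Then*
$$\mathcal E(u_k)=\mathcal E(u)+\mathcal E(u_k')+o(1).$$
*For large $k$ we have $Q(u_k)=Q(u)+Q(u'_k)$, and these three numbers are integers.*

*Proof.* Let $g=[\Phi]$ and $\Phi'_k=g^{-1}\Phi_k$. We write $D_k$, $D$, $D'_k$ for the three covariant derivatives. Then
$$gD'_k\Phi'_k=D_k\Phi_k-(\nabla g)\Phi'_k+iA\Phi_k .$$
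Locally in measure, $\Phi_k\to\Phi$ and $\Phi'_k\to e$. By dominated convergence,
$$gD'_k\Phi'_k=D_k\Phi_k-D\Phi+o(1)\quad\text{in }L^2.$$
Since $D_k\Phi_k\rightharpoonup D\Phi$ and $\nabla A_k\rightharpoonup\nabla A$, the energy splits as claimed. The limit $u$ is $\frac{\delta_0}5$-regular by lower semicontinuity. The last formula then shows that $u_k'$ is $(\frac45\delta_0+o(1))$-regular. So for large $k$ the three values of $Q$ are degrees.

Locally uniformly, $\Psi_k\to\Psi$ and $\Psi'_k\to e$. Since $|\Phi_k-\Phi'_k|=|\Phi-e|$,
$$|\Psi_k(x)-\Psi_k'(x)|\le r|\bar A(x)|+\int\rho_r(z)|\Phi(x+z)-e|\,dz.$$
The right side is independent of $k$ and tends to zero as $|x|\to\infty$. Hence $\Psi_k-[\Psi]\Psi'_k\to0$ uniformly on $\mathbb R^3$. For large $k$ the map $\nu_k$ is therefore homotopic to $[\nu]\nu'_k$. The degree of a pointwise product in $SU(2)$ is the sum of the degrees. ∎

*Proof of Theorem 4.1.*

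*Step 1.* Let $u_k$ be a maximizing sequence for (2.5). We may assume that its terms are almost maximizers. They are then $\frac{\delta_0}{10}$-regular and have bounded energy. Since $\deg\nu_k>0$, the map $\nu_k$ is onto, and after a translation $\nu_k(0)=-e$.

Pass to a subsequence with $u_k\rightharpoonup u$ and $\mathcal E(u'_k)\to m'$. Then $\nu(0)=-e$, so $m:=\mathcal E(u)>0$. By Lemma 4.2,
$$\sigma\psi(m+m')=\lim Q(u_k)\le\sigma\psi(m)+\sigma\psi(m').$$
Since $\psi(m+m')-\psi(m)-\psi(m')=2\Lambda^{-3}mm'$, we get $m'=0$. By Lemma 2.3 (i), $Q(u_k')\to0$. Hence $\mathcal E(u_k)\to m$, and $u$ attains the supremum (2.5).

*Step 2.* Fix such an $m$. Let $\mathcal K$ be the set of maximizers of energy $m$, and let $\mathcal K_0$ consist of those with $\nu(0)=-e$. Step 1 applies to any sequence in $\mathcal K_0$, without translations. This gives the compactness in (i). The other assertions of (i) are clear, and the bounds on $m$ come from Lemma 2.4.

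*Step 3.* In the situation of (ii), weak convergence and $\mathcal E(u_k)\le\mathcal E(u)$ imply that $D_k\Phi_k\to D\Phi$ and $\nabla A_k\to\nabla A$ strongly in $L^2$. So $u_k$ is eventually $\frac{\delta_0}5$-regular. By Lemmas 4.2 and 2.3 (i), the integer $Q(u_k)-Q(u)$ tends to zero. For large $k$, therefore,
$$\sigma\psi(m)=Q(u_k)\le\sigma\psi(\mathcal E(u_k))\le\sigma\psi(m),$$
and $u_k\in\mathcal K$.

*Step 4.* Let $u\in\mathcal K$. There is $R_1\in(0,1]$ such that no element of $\mathcal C$ agreeing with $u$ outside a ball of radius $R_1$ has energy less than $m$. Otherwise there would be elements of energy less than $m$ that differ from $u$ on sets of measure tending to zero. They would converge weakly to $u$, contrary to (ii). So Lemma 3.2 applies with $u_k=u$, $\tau_k=0$ and any $r_k\to0$. This proves (iii). ∎

## 5. The existence theorem

**Main Theorem.** *For every $N\in\mathbb N$ and $\varepsilon>0$ there is $T$ such that, whenever*
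$$\tan^2\theta\ge T\qquad\text{and}\qquad\kappa\ge T,$$
*the Weinberg–Salam energy (1.1) has $N$ stable solitons with distinct positive energies. They are smooth solutions of (1.2), and $1-\varepsilon\le|\Phi|\le1$ on $\mathbb R^3$. Their energies are bounded above, and the depths of their wells are bounded below, by positive constants depending only on $N$.*

For $\theta<\pi/2$ no degree is available, since a gauge transformation unwinds the Higgs field. Also, smallness of $F_W$ in $L^2$ controls $W$ only on bounded sets. We therefore define the well by local closeness to the gauge orbit of $\mathcal K$. Part (ii) of Theorem 4.1 is what makes such a weak condition sufficient.

**Proof of Main Theorem.** We first construct one well for a fixed $\Lambda$.

*Step 1 (a distance between gauge orbits).* Set
$$d(u,v)=\sum_{l\ge1}2^{-l}\min\Big(1,\ \inf_g\|gu-v\|_{L^2(B_l)}\Big).$$
Since $|gu-gv|=|u-v|$ pointwise, $d$ is a pseudometric that depends only on gauge orbits. It is continuous under $L^2_{loc}$ convergence, and $d(u,v)\le C\|u-v\|$.

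Suppose that $u=(A,\Phi)$ and $v=(A',\Phi')$ lie in $\mathcal C$ and that $d(u,v)=0$. Choose $g_k$ with $g_ku\to v$ in $L^2_{loc}$. Then $dg_k\,g_k^{-1}\to i(A'-A)$ in $L^2_{loc}$. So a subsequence converges weakly in $H^1_{loc}$ to a unitary $g$ with
$$dg=i(A'-A)g,\qquad g\Phi=\Phi'.$$
Taking the curl gives $\operatorname{curl}(A'-A)=0$. As $A'-A$ is divergence-free and in $L^2$, it vanishes. So $g$ is constant, and $ge=e$. In particular, $u\in\mathcal K$ if $v\in\mathcal K$.

*Step 2.* There is $\delta>0$ such that
$$u\in\mathcal C,\quad\mathcal E(u)\le m,\quad d(u,\mathcal K_0)\le\delta\qquad\Longrightarrow\qquad u\in\mathcal K. \tag{5.1}$$

Otherwise there are $u_k\in\mathcal C\setminus\mathcal K$ with $\mathcal E(u_k)\le m$ and $d(u_k,\mathcal K_0)\to0$. By Lemma 2.1 and the compactness of $\mathcal K_0$, a subsequence converges weakly to some $u\in\mathcal C$ with $d(u,v)=0$ for some $v\in\mathcal K_0$. By Step 1, $u\in\mathcal K$. This contradicts Theorem 4.1 (ii).

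*Step 3 (the barrier).* For an arbitrary configuration $u$ put $d_*(u)=\inf_yd(u(\cdot+y),\mathcal K_0)$, and define
$$\mathcal S=\{u:\ d(u,\mathcal K_0)\le\delta\},\qquad\mathcal U=\{u:\ d_*(u)<\delta/2\}.$$
The function $d_*$ is Lipschitz for $\|\cdot\|$. So $\mathcal U$ is open and invariant, and every element of its closure has a translate in $\mathcal S$.

**Claim.** *Let $\mu_k,\kappa_k\to\infty$, and let $E_k$ be the corresponding energies. Let $u_k\in\mathcal S$ satisfy $\limsup E_k(u_k)\le m$. Then, after gauge transformations, a subsequence converges weakly in $H^1_{loc}$ to some $v=(A,\Phi)\in\mathcal K$. Along it $E_k(u_k)\to m$, $d_*(u_k)\to0$, and*
$$h_k:=|D_k\Phi_k|^2+\kappa_k(1-|\Phi_k|^2)^2\to|D\Phi|^2\quad\text{in }L^1(\mathbb R^3). \tag{5.2}$$

Indeed, Lemma 1.5 gives a limit $v\in\mathcal S$ with $F_W=0$ and $|\Phi|=1$. By Lemma 2.1 we may take $v\in\mathcal C$. Lower semicontinuity gives $\mathcal E(v)\le m$, so $v\in\mathcal K$ by (5.1). Then $\mathcal E(v)=m$, and no energy is lost in the limit. Thus $D_k\Phi_k\to D\Phi$ strongly in $L^2$, and the potential energy tends to zero. This is (5.2). Finally, a translate of $v$ lies in $\mathcal K_0$, so $d_*(u_k)\to0$.

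By the Claim there are $\eta>0$ and $T\ge1$ such that, for all $\mu,\kappa\ge T$,
$$u\in\mathcal S,\quad E(u)\le m+\eta\qquad\Longrightarrow\qquad u\in\mathcal U,\quad E(u)>m/2. \tag{5.3}$$
An element of $\partial\mathcal U$ has a translate in $\mathcal S\setminus\mathcal U$. Hence $E>m+\eta$ on $\partial\mathcal U$.

*Step 4 (minimization).* Fix $\mu,\kappa\ge T$. Since $\mathcal K_0\subset\mathcal S$, we have $\inf_{\mathcal S}E\le m$. By Lemma 1.5, any minimizing sequence in $\mathcal S$ has, after gauge transformations, a subsequence converging weakly to a minimizer $u\in\mathcal S$. Since the energies converge, $S(u_k)\to S(u)$ strongly in $L^2$. By (5.3), $u\in\mathcal U$.

Every element of $\mathcal U$ has a translate in $\mathcal S$. Therefore
$$m/2<\inf_{\mathcal U}E=\inf_{\mathcal S}E\le m,$$
and Definition 1.2 (ii) holds. So $\mathcal U$ is a well of depth at least $\eta$. Its minimizers are smooth solutions by Lemma 1.3.

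*Step 5 (the Higgs field has no zeros).* Let $u_k$ be minimizers for parameters $\mu_k,\kappa_k\to\infty$, and let $x_k$ be arbitrary points. We show that $|\Phi_k(x_k)|\to1$. After translations and passage to a subsequence, (5.2) holds. Put
$$f_k(s)=s^{-1}\int_{B_s(x_k)}h_k .$$

By the first equation of (1.2), the tensor $P_{il}=2\operatorname{Re}\langle D_i\Phi_k,D_l\Phi_k\rangle-\delta_{il}h_k$ satisfies
$$\sum_i\partial_iP_{il}=2\sum_i\operatorname{Re}\langle D_i\Phi_k,\mathcal F_{il}\Phi_k\rangle,$$
where $\mathcal F$ is the curvature of $\mathcal A_k$. Also $\operatorname{tr}P\le-h_k$, $|\Phi_k|\le1$ and $\|\mathcal F\|_{L^2}^2\le m$. Multiplying by $(x-x_k)_l$ and integrating over $B_s(x_k)$, we find
$$f_k'(s)\ge-Cs^{-1}\int_{B_s(x_k)}|\mathcal F||D_k\Phi_k|\ge-C\sqrt{m\,f_k(s)/s}.$$
Hence, for $s\le R$,
$$\sqrt{f_k(s)}\le\sqrt{f_k(R)}+C\sqrt{mR}.$$
Take $s=\kappa_k^{-1/2}$. Let $k\to\infty$ using (5.2), and then $R\to0$ using Theorem 4.1 (iii). We obtain $f_k(\kappa_k^{-1/2})\to0$.

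Now rescale the ball of radius $\kappa_k^{-1/2}$ about $x_k$ to $B_1$. The rescaled fields satisfy
$$\sum_jD_jD_j\Phi_k=-2(1-|\Phi_k|^2)\Phi_k,\qquad \int_{B_1}|D\Phi_k|^2+(1-|\Phi_k|^2)^2+|\mathcal F|^2\to0.$$
In Uhlenbeck's Coulomb gauge [U] the connections are bounded in $H^1(B_1)$. So $\Delta\Phi_k$ is bounded in $L^{3/2}$. On smaller balls $\nabla\Phi_k$ is then bounded in $L^3$, hence $\Delta\Phi_k$ in $L^2$, and hence $\Phi_k$ in $C^{1/2}$. Since $1-|\Phi_k|^2\to0$ in $L^2(B_1)$, it follows that $|\Phi_k(0)|\to1$.

Consequently, after enlarging $T$, every minimizer in $\mathcal U$ satisfies $|\Phi|\ge1-\varepsilon$ on $\mathbb R^3$.

*Step 6.* Since $c\Lambda^3\le m\le C\Lambda^3$, we can choose $\Lambda_1,\dots,\Lambda_N$ so that the corresponding energies satisfy $m_{i+1}>2m_i$. Let $T$ be the largest of the $N$ thresholds. The $i$-th well contains a stable soliton with energy in $(m_i/2,m_i]$, and these intervals are disjoint. This proves the Main Theorem. ∎

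## References

[B] E. Babaev, *Non-Meissner electrodynamics and knotted solitons in two-component superconductors*, Phys. Rev. B **79** (2009), 104506.

[BFN] E. Babaev, L. D. Faddeev and A. J. Niemi, *Hidden symmetry and knot solitons in a charged two-condensate Bose system*, Phys. Rev. B **65** (2002), 100512.

[BN] H. Brezis and L. Nirenberg, *Degree theory and BMO, I*, Selecta Math. **1** (1995), 197–263.

[BTT] C. Bachas, P. Tinyakov and T. N. Tomaras, *On spherically-symmetric solutions in the two-Higgs standard model*, arXiv:hep-ph/9606348.

[C] Y. M. Cho, *Electroweak knot*, arXiv:hep-th/0110076.

[CaL] T. Cazenave and P.-L. Lions, *Orbital stability of standing waves for some nonlinear Schrödinger equations*, Comm. Math. Phys. **85** (1982), 549–561.

[CL] M. Cicalese and G. P. Leonardi, *A selection principle for the sharp quantitative isoperimetric inequality*, Arch. Ration. Mech. Anal. **206** (2012), 617–643.

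[GSY] A. Gorsky, M. Shifman and A. Yung, *Revisiting the Faddeev–Skyrme model and Hopf solitons*, Phys. Rev. D **88** (2013), 045026.

[HKKR] C. Herdeiro, J. Kunz, B. Kleihaus and E. Radu, *Electroweak balls: non-topological solitons in the Weinberg–Salam theory*, arXiv:2609.19293.

[HL] R. Hardt and F.-H. Lin, *Mappings minimizing the $L^p$ norm of the gradient*, Comm. Pure Appl. Math. **40** (1987), 555–588.

[JPW] J. Jost, X. Peng and G. Wang, *Variational aspects of the Seiberg–Witten functional*, arXiv:dg-ga/9504003.

[JS] J. Jäykkä and J. M. Speight, *Supercurrent coupling destabilizes knot solitons*, Phys. Rev. D **84** (2011), 125035.

[KM] F. R. Klinkhamer and N. S. Manton, *A saddle-point solution in the Weinberg–Salam theory*, Phys. Rev. D **30** (1984), 2212–2220.

[KS] R. V. Kohn and P. Sternberg, *Local minimisers and singular perturbations*, Proc. Roy. Soc. Edinburgh A **111** (1989), 69–84.

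[L] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case, part 1*, Ann. Inst. H. Poincaré Anal. Non Linéaire **1** (1984), 109–145.

[LY] F.-H. Lin and Y. Yang, *Existence of energy minimizers as stable knotted solitons in the Faddeev model*, Comm. Math. Phys. **249** (2004), 273–303.

[M] N. S. Manton, *Topology in the Weinberg–Salam theory*, Phys. Rev. D **28** (1983), 2019–2026.

[RGB] F. N. Rybakov, J. Garaud and E. Babaev, *Kelvin knots in superconducting state*, arXiv:1807.02509.

[RV] E. Radu and M. S. Volkov, *Stationary ring solitons in field theory – knots and vortons*, Phys. Rep. **468** (2008), 101–151.

[S] J. M. Speight, *Supercurrent coupling in the Faddeev–Skyrme model*, J. Geom. Phys. **60** (2010), 599–610.

[SS] C.-H. Sheu and M. Shifman, *More on classical stability of Hopf-like solitons of the toroidal-twisted type*, arXiv:2605.00757.

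[SU] R. Schoen and K. Uhlenbeck, *Regularity of minimizing harmonic maps into the sphere*, Invent. Math. **78** (1984), 89–100.

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. **83** (1982), 31–42.

[VK] A. F. Vakulenko and L. V. Kapitanskii, *Stability of solitons in $S^2$ in the nonlinear $\sigma$-model*, Soviet Phys. Dokl. **24** (1979), 433–434.

[W] K. Wehrheim, *Uhlenbeck compactness*, European Mathematical Society, Zürich, 2004.
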